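\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PO}{\mathcal{P}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Minimal homeomorphisms with prescribed shape]{Minimal homeomorphisms with prescribed shape, $K$-theory and homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B05, 55P55, 19L99, 46L35}
\keywords{minimal homeomorphisms, shape, $K$-theory, toral automorphisms}

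\begin{document}

\begin{abstract}
We prove that every connected compact metric space has the shape, and hence the $K$-theory and \v{C}ech cohomology, of an infinite space carrying a minimal, uniquely ergodic homeomorphism. Connectedness cannot be dropped. This answers a question of Deeley, Putnam and Strung, who treated finite CW-complexes. We also prescribe the induced map. Every homotopy self-equivalence of a simply connected finite complex is realized up to shape, and every pair of automorphisms of countable abelian groups is realized on $K$-theory, which answers two further questions of the same authors. First cohomology does give an obstruction. We show that it is sharp for tori, and determine the homotopy classes of minimal homeomorphisms of $\T^n$ for every $n$. From dimension five onwards these need not be quasi-unipotent.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

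The algebraic topology of a space can prevent it from carrying a minimal homeomorphism. On a finite complex of nonzero Euler characteristic, for example, every homeomorphism has a periodic point \cite{Ful}. Arguments of this kind depend on good local structure. Deeley, Putnam and Strung showed how badly they can fail without it, by constructing an infinite minimal system on a space with the cohomology of a point \cite{DPS:Z}. They then asked whether any obstruction survives.

\begin{question}[{\cite[Question 0.1]{DPS}}]\label{q1}
Given a compact metric space $W$, is there an infinite minimal dynamical system whose space has the $K$-theory and \v{C}ech cohomology of $W$?
\end{question}

The $K$-theory of a crossed product depends on the induced map as well as on the space, so their later paper asks for more.

\begin{question}[{\cite[Questions A and B]{DPS:K}}]\label{q2}
Given countable abelian groups $G_0$ and $G_1$, is there a connected infinite minimal system $(X,\varphi)$ with $K^0(X)\cong\Z\oplus G_0$ and $K^1(X)\cong G_1$? Can $\varphi$ be made to induce given automorphisms $\sigma_0$ of $G_0$ and $\sigma_1$ of $G_1$?
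\end{question}

Question~\ref{q1} is answered in \cite{DPS} for connected finite CW-complexes. The first part of Question~\ref{q2} is answered in \cite{DPS:K} for finitely generated groups, and the second for automorphisms induced by finite order homeomorphisms of finite complexes. The proofs use the skew products of Glasner and Weiss \cite{GW}, with a Hilbert cube manifold as fibre. We remove the hypotheses of finite generation and finite order, and our spaces are finite dimensional whenever the data are.

The results are best stated in terms of shape. Two systems are \emph{shape conjugate} if a shape equivalence intertwines the maps; see Section~\ref{Sect:Prelim}. They then have the same $K$-theory and cohomology rings, with the same induced maps. A system is \emph{strictly ergodic} if it is minimal and uniquely ergodic.

\begin{theorem}\label{ThmA}
In each of the following cases, $(W,f)$ is shape conjugate to an infinite strictly ergodic system $(X,\varphi)$ with $\dim X\le\dim W+3$.
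\begin{enumerate}
\item $W$ is any connected compact metric space, and $f$ is the identity or any other equicontinuous homeomorphism.
\item $W$ is a simply connected finite CW-complex, and $f$ is any homotopy equivalence.
\item $W$ is the reduced suspension of a path connected pointed compact metric space, and $f$ is the suspension of any pointed homotopy equivalence.
\end{enumerate}
\end{theorem}

Thus Question~\ref{q1} has a positive answer for every connected $W$. For disconnected $W$ the answer can be negative (Example~\ref{disconnected}). Question~\ref{q2} has a positive answer with no restriction.

\begin{theorem}\label{ThmB}
Let $\sigma_0,\sigma_1$ be automorphisms of countable abelian groups $G_0,G_1$. There is a connected infinite strictly ergodic system $(X,\varphi)$ with $\dim X\le7$ and
\[
(K^0(X),\varphi^*)\cong(\Z\oplus G_0,\id\oplus\,\sigma_0),\qquad (K^1(X),\varphi^*)\cong(G_1,\sigma_1).
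\]
\end{theorem}

Some hypothesis on $f$ is needed in Theorem~\ref{ThmA}, because a minimal homeomorphism of a connected space cannot act hyperbolically on any nonzero part of $H^1$. Tori are the test case. Dos Santos and Urz\'ua-Luz \cite{SU} proved that, for $n\le4$, a matrix in $\GL(n,\Z)$ is induced by a minimal homeomorphism of $\T^n$ exactly when $1$ is an eigenvalue and all eigenvalues are roots of unity. They left the case $n\ge5$ open. The answer there is different.

\begin{theorem}\label{ThmC}
Let $A\in\GL(n,\Z)$, $n\geq 1$, have characteristic polynomial $\chi_A$.
\begin{enumerate}
\item $(\T^n,A)$ is shape conjugate to a minimal system if and only if every irreducible factor of $\chi_A$ over $\mathbb{Q}$ has a root of modulus one.
\item $A$ is homotopic to a minimal homeomorphism of $\T^n$ if and only if this condition holds and $\chi_A(1)=0$.
\end{enumerate}
\end{theorem}

We do not characterize all systems $(W,f)$ that are shape conjugate to minimal ones, and we make no claim of smoothness in Theorem~\ref{ThmC}.

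Our constructions descend from approximation by conjugation \cite{AK,FH}. The idea of running a homotopy slowly along the orbits of a minimal base is due to Glasner and Weiss \cite{GW}. A general compact space may have no homeomorphisms by which to conjugate, however. For Theorems~\ref{ThmA} and~\ref{ThmB} we therefore embed the system in a shift on a product of Hilbert cubes and deform the embedding through pseudo-orbits. Minimal subsets of such shifts are familiar from mean dimension theory \cite{LW}; the point here is to control their shape. For Theorem~\ref{ThmC}, we shrink most of the torus to a small neighbourhood of a finite set and then move it along a dense direction in which the automorphism is isometric.

Section~\ref{Sect:Prelim} fixes notation. Section~\ref{Sect:Min} gives the general construction and proves Theorem~\ref{ThmA}. Theorems~\ref{ThmB} and~\ref{ThmC} are proved in Sections~\ref{Sect:K} and~\ref{Sect:Tori}, and the latter can be read directly after Section~\ref{Sect:Prelim}. Section~\ref{Sect:Cstar} gives an application to $\mathrm{C}^*$-algebras.

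\section{Preliminaries}\label{Sect:Prelim}

A \emph{system} $(W,f)$ is a nonempty compact metric space with a continuous self-map. In a minimal system the map is always a homeomorphism. A homeomorphism $f$ is \emph{equicontinuous} if the family $\{f^n\mid n\in\Z\}$ is.

For a finite polyhedron $P$, let $[W,P]$ be the set of homotopy classes of maps $W\to P$. This set is countable, and it is continuous in $W$:
\begin{equation}\label{cont}
[\varprojlim W_k,P]=\varprojlim\nolimits^{\mathrm{op}}[W_k,P]:=\varinjlim\,[W_k,P].
\end{equation}
In particular, a map from a closed subset to $P$ extends to a neighbourhood, and two maps that are homotopic on a closed subset are homotopic on a neighbourhood. A \emph{shape equivalence} between compact metric spaces $X$ and $W$ is a family of bijections $[X,P]\to[W,P]$, natural in $P$. See \cite{MS} for these notions. We call it a \emph{shape conjugacy} between $(X,\varphi)$ and $(W,f)$ if it intertwines $\varphi^*$ and $f^*$. Since $K$-theory and \v{C}ech cohomology are represented by CW-complexes, a shape conjugacy gives equivariant ring isomorphisms in both theories. Cohomology will have integer coefficients.

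We fix the following system throughout. It is obtained by applying \cite{DPS:Z} to a strictly ergodic diffeomorphism of $S^3$ from \cite{FH}; see also \cite[Theorem 2.1 and Section 3]{DPS}.

\begin{theorem}[Deeley--Putnam--Strung]\label{Z}
There is an infinite strictly ergodic system $(Z,\zeta)$ such that $\dim Z\le3$ and $Z$ is an inverse limit of contractible compact metric spaces.
\end{theorem}

Write $\mu$ for its invariant measure. Let $Q=\{x\in\ell^2\mid 0\le x_i\le2^{-i}\}$ be the Hilbert cube, with the norm metric, and put
\[
\Omega=Z\times Q^{\Z},\qquad T(z,(x_n)_n)=(\zeta(z),(x_{n+1})_n).
\]
Given a system $(W,f)$, embed $W$ in $Q$ and define
\[
W_f=\{y\in W^{\Z}\mid y_{n+1}=f(y_n)\text{ for all }n\},\qquad Y_f=Z\times W_f\subseteq\Omega .
\]
The set $Y_f$ is compact and $T$-invariant. As $W_f$ is the inverse limit of copies of $W$ under $f$, Theorem~\ref{Z} and continuity give the following.

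\begin{lemma}\label{natext}
We have $\dim Y_f\le\dim W+3$. The map $Y_f\to W$, $(z,y)\mapsto y_0$, intertwines $T$ and $f$. It is a shape conjugacy if $f$ is a homotopy equivalence. It induces an isomorphism on $K$-theory, or on cohomology, whenever $f$ does.
\end{lemma}

For $\delta>0$, let $\PO_\delta$ be the set of $x\in Q^\Z$ such that, for every $n$, some $w\in W$ satisfies
\[
\|x_n-w\|<\delta,\qquad\|x_{n+1}-f(w)\|<\delta .
\]
These are the \emph{$\delta$-pseudo-orbits}. By compactness, every neighbourhood of $Y_f$ in $\Omega$ contains $Z\times\PO_\delta$ for some $\delta$.

\section{Minimal systems}\label{Sect:Min}

We first isolate a property of $(W,f)$ which allows $Y_f$ to be replaced by a strictly ergodic system of the same shape. We then verify it for two classes of systems.

\subsection{Flexible systems}

Fix $(W,f)$ and write $Y=Y_f$. A continuous map $g:Y\to Q$ determines an equivariant map
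\[
\hat g:Y\to\Omega,\qquad \hat g(z,y)=\big(z,(g(T^n(z,y)))_{n\in\Z}\big).
\]
A \emph{$\delta$-deformation} is a homotopy $g_t:Y\to Q$, $0\le t\le1$, such that $\hat g_0$ is the inclusion and $\hat g_t(Y)\subseteq Z\times\PO_\delta$ for every $t$. Individual points may move a long way during a $\delta$-deformation, however small $\delta$ is.

Let $K\subseteq\Omega$ be compact and invariant. For an open set $U$, call $K$ \emph{$U$-good} if every orbit in $K$ meets $U$. For $F\in C(\Omega,\R)$ and $\epsilon>0$, call $K$ \emph{$(F,\epsilon)$-good} if the integrals of $F$ against any two invariant probability measures on $K$ differ by less than $\epsilon$. Each property passes from $K$ to all compact invariant subsets of some neighbourhood of $K$. For the first, use the neighbourhood $\bigcup_nT^n(U)$. For the second, use weak-$*$ compactness.

We call $(W,f)$ \emph{flexible} if, for every $\delta>0$, the following hold.
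\begin{enumerate}
\item[(F1)] For every open $U\subseteq\Omega$ meeting $Y$, there is a $\delta$-deformation such that $\hat g_1(Y)$ is $U$-good.
\item[(F2)] For every $F$ and $\epsilon$, there is a $\delta$-deformation such that $\hat g_1(Y)$ is $(F,\epsilon)$-good.
\end{enumerate}

\begin{theorem}\label{limit}
If $(W,f)$ is flexible, then $(Y_f,T)$ is shape conjugate to a strictly ergodic extension $(X,\varphi)$ of $(Z,\zeta)$ with $\dim X\le\dim Y_f$.
\end{theorem}

\begin{proof}
We construct embeddings $e_k:Y\to\Omega$ of the form $\hat g$, and open sets $N_k\supseteq e_k(Y)$, such that:
\begin{enumerate}
\item[(a)] $e_{k+1}$ is homotopic to $e_k$ within $N_k$;
\item[(b)] $\overline{N}_{k+1}\cup T(N_{k+1})\cup T^{-1}(N_{k+1})\subseteq N_k$;
\item[(c)] $N_k$ lies in the $1/k$-neighbourhood of $e_k(Y)$;
\item[(d)] if $\dim Y<\infty$, then $N_k$ has a finite open cover of mesh less than $1/k$ and multiplicity at most $\dim Y+1$.
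\end{enumerate}
We start with the inclusion $e_1$. Once $e_{k+1}$ has been chosen to satisfy (a), the other conditions hold for every sufficiently small neighbourhood $N_{k+1}$ of its image. In passing from $k$ to $k+1$ we can also carry out any one of the following tasks.

\emph{Task 1. Given an open set $U$, if it meets $e_k(Y)$, make every compact invariant subset of $N_{k+1}$ $U$-good.}
Write $e_k=\hat g$. By Tietze's theorem $g$ extends over $\Omega$, so $e_k$ extends to an equivariant map $E:\Omega\to\Omega$ preserving the $Z$-coordinate. Choose $\delta$ with $Z\times\PO_\delta\subseteq E^{-1}(N_k)$ and apply (F1) to $E^{-1}(U)$. Then $E\circ\hat g_t$ is a homotopy in $N_k$ from $e_k$ to a map of the form $\hat g'$ whose image is $U$-good. Replace a far tail of the coordinates of $g'$ by the coordinates of an embedding of $Y$. This gives an embedding $e_{k+1}$ as close to $\hat g'$ as we wish. If it is close enough, its image is $U$-good and the straight line homotopy to $\hat g'$ stays in $N_k$. Now take $N_{k+1}$ small.

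\emph{Task 2. Given $F$ and $\epsilon$, make every compact invariant subset of $N_{k+1}$ $(F,\epsilon)$-good.}
Argue in the same way, applying (F2) to $F\circ E$. Here we use that invariant measures lift along factor maps.

\emph{Task 3. Given a class in $[Y,P]$, represent it as $u\circ e_{k+1}$ with $u:\overline N_{k+1}\to P$.}
Take $e_{k+1}=e_k$. Since this is an embedding, a representative of the class extends from $e_k(Y)$ to a neighbourhood.

\emph{Task 4. Given $j\le k$ and $u,u'\in[\overline N_j,P]$ with $u\circ e_j\simeq u'\circ e_j$, make $u$ and $u'$ homotopic on $\overline N_{k+1}$.}
Take $e_{k+1}=e_k$. By (a), the maps are homotopic on $e_k(Y)$, and hence on a neighbourhood.

Let $U$ range over a countable base, $F$ over a countable dense set, $\epsilon$ over the positive rationals, and $P$ over the finite polyhedra up to homeomorphism. Only countably many tasks arise at each stage, so we can schedule each of them infinitely often.

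Put $X=\bigcap_kN_k=\bigcap_k\overline N_k$ and $\varphi=T|_X$. By (b), $X$ is nonempty, compact and invariant. It projects onto $Z$ because $\zeta$ is minimal. Condition (d) gives the bound on dimension. If a basic open set $U$ meets $X$, then by (c) it meets $e_k(Y)$ for all large $k$, so $X$ is $U$-good. Thus $\varphi$ is minimal. It is uniquely ergodic by Task 2.

By (a) and \eqref{cont}, the formula $u\mapsto u\circ e_k$ defines a map
\[
[X,P]=\varinjlim\,[\overline N_k,P]\longrightarrow[Y,P],
\]
natural in $P$. It is surjective by Task 3 and injective by Task 4. It intertwines the dynamics by (b) and the equivariance of the $e_k$.
\end{proof}

All our deformations are supported on towers.

\begin{lemma}\label{tower}
Let $O\subseteq Y$ be open, with the sets $T^n(O)$, $|n|\le h$, pairwise disjoint. Let $\Gamma:O\times[0,1]\to\PO_\delta$ be continuous, with
\[
\Gamma((z,y),s)_n=y_n\quad\text{whenever }s=0\text{ or }|n|\ge h.
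\]
For every compact $O_0\subseteq O$ there is a $\delta$-deformation such that $g_1(T^nx)=\Gamma(x,1)_n$ for all $x\in O_0$ and $|n|\le h$.
\end{lemma}

\begin{proof}
Choose a continuous $\kappa:Y\to[0,1]$, compactly supported in $O$ and equal to $1$ on $O_0$. Set $g_t(T^nx)=\Gamma(x,t\kappa(x))_n$ for $x\in O$ and $|n|\le h$, and $g_t(z,y)=y_0$ off the tower. This is continuous. Along any orbit, two consecutive values of $g_t$ are either consecutive terms of one sequence $\Gamma(x,s)$ or are both unchanged.
\end{proof}

\subsection{Equicontinuous systems}

Suppose that $W$ is connected and $f$ is an equicontinuous homeomorphism. Then $y\mapsto y_0$ identifies $W_f$ with $W$, and the metric $d_\infty(x,x')=\sup_n\|x_n-x'_n\|$ induces the topology of $W_f$. The next proof uses the shifted grids of Kolmogorov and Ostrand \cite{Ost}.

\begin{lemma}\label{rest}
Let $y^*\in W_f$ and $\delta,\epsilon\in(0,1)$. There are $m\in\N$ and a $d_\infty$-continuous homotopy $H_s:W_f\to Q^\Z$, $0\le s\le1$, starting at the inclusion, such that for every $y\in W_f$:
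\begin{enumerate}
\item $d_\infty(H_s(y),W_f)<\delta$ for all $s$;
\item $H_s(y)=y^*$ on a union of at most $m$ intervals of total length greater than $1-\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $r\in\N$ and $\theta>0$ so that two points of $W\subseteq Q$ whose first $r$ coordinates differ by at most $\theta$ have orbits at $d_\infty$-distance less than $\delta$. Take $m>2r/\epsilon$. For $1\le j\le m$, let $C_j$ consist of the points of $W$ whose first $r$ coordinates all have distance at least $\theta/(3m)$ from $\theta(j/m+\Z)$. A given coordinate violates this for at most one $j$. Hence every point lies in at least $m-r$ of the sets $C_j$.

Fix $j$. The open cubes of the $j$th grid cut out finitely many disjoint nonempty open sets $V\subseteq W$ of $d_\infty$-diameter at most $\delta$, and these cover $C_j$. Choose $y_V\in V$. Since $W$ is connected, a finite chain in $W_f$ with steps shorter than $\delta$ joins $y_V$ to $y^*$. For $y\in V$, let $\Lambda(y,\cdot):[0,1]\to Q^\Z$ be the polygonal path that goes from $y$ to $y_V$ and then along this chain. Choose a continuous $\lambda:W\to[0,1]$, equal to $1$ on $C_j$ and compactly supported in the union of the sets $V$. Then $(s,y)\mapsto\Lambda(y,s\lambda(y))$, extended by the constant homotopy, starts at the inclusion, satisfies (1), and ends by sending $C_j$ to $y^*$.

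On $[(j-1)/m,j/m]$, let $H$ run this homotopy, rest for a proportion $1-\epsilon/2$ of the interval, and run it backwards. Then (2) holds because $(1-r/m)(1-\epsilon/2)>1-\epsilon$.
\end{proof}

\begin{proposition}\label{equi}
An equicontinuous homeomorphism of a connected compact metric space is flexible.
\end{proposition}

\begin{proof}
Given $y^*$ and $\epsilon$, take $H$ from Lemma~\ref{rest} with $\delta/2$ in place of $\delta$. For $h\in\N$ put
\[
a_n=\max\{0,1-|n|/h\},\qquad\Gamma((z,y),s)_n=H_{sa_n}(y)_n .
\]
By uniform continuity of $H$, the map $\Gamma$ takes values in $\PO_\delta$ when $h$ is large. For each $y$, we have $\Gamma((z,y),1)_n=y_n^*$ whenever $a_n$ lies in one of the intervals of Lemma~\ref{rest}(2). We apply Lemma~\ref{tower} with $O=V\times W_f$ and $O_0=V_0\times W_f$, for suitable $V_0\subseteq V\subseteq Z$.

For (F1), choose $(z^*,y^*)\in U\cap Y$ and take $\epsilon=1/2$. After shrinking $U$, membership in it depends only on $z$ and the coordinates with $|n|\le L$. The closure $G$ of $\{f^n\}$ is a compact group commuting with $\zeta\times f$. A minimal subset of $Z\times Gy^*$ projects onto $Z$, so one of its $G$-translates contains $(z^*,y^*)$. Therefore
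\[
J=\{n\mid T^n(z^*,y^*)\in U\}
\]
has bounded gaps. If $h$ is large, then for every $y$ there is $n\in J$, with $|n|\le h-L$, such that $\Gamma((z,y),1)_i=y^*_i$ for $|i-n|\le L$. Choose an open $V\ni z^*$ such that the sets $\zeta^n(V)$, $|n|\le h$, are disjoint and $T^n(V\times\{y^*\})\subseteq U$ for all $n\in J\cap[-h,h]$. Let $V_0\subseteq V$ be a compact neighbourhood of $z^*$. Every orbit in $Y$ enters $O_0$, and so its image under $\hat g_1$ meets $U$.

For (F2), we may assume by approximation that $F$ depends only on $z$ and the coordinates with $|n|\le L$. Take any $y^*$. By the Rokhlin lemma and regularity of $\mu$, there is a compact $V_0$ whose translates $\zeta^n(V_0)$, $|n|\le h$, are disjoint and have total measure greater than $1-\epsilon$. Let $V$ be an open neighbourhood whose corresponding translates are still disjoint. If $h$ is large compared with $m(L+1)/\epsilon$, then for every $(z,y)\in O_0$ the equality
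\[
F(T^n\hat g_1(z,y))=F(T^n(z,y^*))
\]
fails for at most $2\epsilon(2h+1)$ values of $n\in[-h,h]$. Every invariant probability measure $\nu$ on $Y$ projects to $\mu$. Consequently
\[
\Big|\int F\circ\hat g_1\,d\nu-\sum_{|n|\le h}\int_{V_0}F(T^n(z,y^*))\,d\mu(z)\Big|\le5\epsilon\|F\| .
\]
The sum does not depend on $\nu$, and every invariant measure on $\hat g_1(Y)$ is the image of some $\nu$. Since $\epsilon$ was arbitrary, (F2) follows.
\end{proof}

\subsection{Conical systems}

A map can act in a complicated way on cohomology and still have almost no recurrence, if it drifts along a cone coordinate. This device appears in Shub's example of a degree two map of $S^2$ with only two nonwandering points \cite{Shub}. We use it at every stage of a filtration.

For a pointed space $(A,*)$, let $CA$ be the quotient of $A\times[0,1]$ in which $(A\times\{0\})\cup(\{*\}\times[0,1])$ is collapsed to a point. We call $(W,f)$ \emph{conical} if there is an $f$-invariant filtration $\{p\}=W_0\subseteq\dots\subseteq W_m=W$ such that, for $1\le k\le m$:
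\begin{enumerate}
\item $W_k$ is obtained by attaching $CA_k$ to $W_{k-1}$ along a pointed map $A_k\times\{1\}\to W_{k-1}$, where $A_k$ is a path connected compact metric space;
\item there is a pointed map $f_k:A_k\to A_k$ with $f(a,t)=(f_k(a),2t)$ for $t\le1/2$, and $f(a,t)\in W_{k-1}$ for $t\ge1/2$.
\end{enumerate}
For $0<\eta<1$, put
\[
D_k(\eta)=\{(a,t)\in CA_k\mid a\ne*,\ 0<t<\eta\}.
\]
This set is open in $W_k$, and its closure shrinks to $p$ as $\eta\to0$. Its boundary in $W_k$ lies in $A_k\times\{\eta\}$, a path connected set containing $p$.

While an orbit stays in $W_k\setminus W_{k-1}$, its cone coordinate doubles at each step. Hence every point reaches $p$ after finitely many steps. Also, if $y\in W_f$ is not the constant sequence $\bar p$, then for some $k$ and every $\eta$ we have $y_{-n}\in D_k(\eta)$ for all large $n$.

The time taken to reach $p$ is in general unbounded. Along a path, it can be made bounded at the cost of small errors.

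\begin{lemma}\label{absorb}
Let $(W,f)$ be conical, let $\delta>0$, and let $\gamma_0$ be a path in $W$ starting at $p$. There are paths $\gamma_1,\dots,\gamma_r$ in $W$ starting at $p$, with $\gamma_r$ constant, such that $\|\gamma_{i+1}(s)-f(\gamma_i(s))\|<\delta$ for all $i<r$ and all $s$.
\end{lemma}

\begin{proof}
By following $\gamma_0$ with its reverse, it suffices to treat loops at $p$. Suppose that the loop $\gamma=f\circ\gamma_0$ lies in $W_k$, with $k\geq 1$. Let $V$ be the open $\delta/2$-ball about $p$, and choose $\eta$ so that $V$ contains the image of $A_k\times[0,\eta]$. Write $D=D_k(\eta)$.

By the Lebesgue number lemma, $[0,1]$ splits into finitely many intervals, each mapped by $\gamma$ into $V$ or off $\overline D$. After merging adjacent intervals of the first kind, no endpoint is mapped into $D$. In each interval that meets $\gamma^{-1}(D)$, the infimum and supremum of that set are mapped to $\partial D$. Between these two times, replace $\gamma$ by a path in $A_k\times\{\eta\}$.

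The resulting loop $\gamma_1$ is within $\delta$ of $\gamma$ and avoids $D$. Hence $f^l\circ\gamma_1$ lies in $W_{k-1}$ once $2^l\eta\ge1$. Take these iterates as the next loops, and conclude by induction on $k$.
\end{proof}

\begin{proposition}\label{conical}
Every conical system is flexible.
\end{proposition}

\begin{proof}
Every forward orbit in $Y$ has limit set $Z\times\{\bar p\}$. In particular $Y$ is uniquely ergodic, so the constant deformation gives (F2).

For (F1), choose $(z^*,y^*)\in U\cap Y$. For large $L$ and a small neighbourhood $V$ of $z^*$, the set $U$ contains every $(z,x)$ with $z\in V$ and $x_n=y^*_n$ for $|n|\le L$. Increasing $L$, we can join $p$ to $y^*_{-L}$ by a path $\gamma$ along a cone line, staying within $\delta$ of $p$. (If $y^*=\bar p$, take $\gamma$ constant.) Apply Lemma~\ref{absorb} to $\gamma_0=f^{2L}\circ\gamma$, and define
\[
x^s_n=\begin{cases}
f^{n+L}(\gamma(s)),&|n|\le L,\\
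\gamma_{n-L}(s),&L<n\le L+r,\\
p,&\text{otherwise.}
\end{cases}
\]
Then $s\mapsto x^s$ is a path in $\PO_\delta$, with $x^0=\bar p$ and $x^1_n=y^*_n$ for $|n|\le L$.

Put $h=L+r+2$. Choose an open neighbourhood $O\subseteq V\times W_f$ of $(z^*,\bar p)$ such that the sets $T^n(O)$, $|n|\le h$, are disjoint, and such that $\|y_n-p\|<\delta$ for $(z,y)\in O$ and $|n|\le h$. Set $\Gamma((z,y),s)_n=y_n$ for $|n|\ge h$. For $|n|<h$, set
\[
\Gamma((z,y),s)_n=\begin{cases}(1-2s)y_n+2sp,&s\le1/2,\\ x_n^{2s-1},&s\ge1/2.\end{cases}
\]
Two consecutive terms of this sequence are consecutive terms of $y$, or of some $x^{s'}$, or are both within $\delta$ of the fixed point $p$. So $\Gamma$ takes values in $\PO_\delta$. Apply Lemma~\ref{tower} with $O_0$ a compact neighbourhood of $(z^*,\bar p)$. Every orbit enters $O_0$, and $\hat g_1(O_0)\subseteq U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
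Changing $f$ by a homotopy, or transporting it along a homotopy equivalence, preserves the shape conjugacy class. By Lemma~\ref{natext} and Theorem~\ref{limit}, it suffices to reach a flexible system in this way without increasing dimension.

Case (1) is Proposition~\ref{equi}. In case (3), the suspension of $f_1$ is homotopic to the conical map $(a,t)\mapsto(f_1(a),\min\{2t,1\})$.

In case (2), pass to a minimal cell structure \cite[Proposition 4C.1]{Hat}. We may then assume that $W$ has one $0$-cell $p$, no $1$-cells and pointed attaching maps, and that $f$ is cellular. Let $W_k$ be the $k$-skeleton. It is obtained by attaching $CA_k$, where $A_k$ is a wedge of $(k-1)$-spheres with $k\ge2$, or a point. Write $\chi_k:CA_k\to W_k$ for the characteristic map.

Suppose that $f$ is already conical on $W_{k-1}$, where $k\geq 2$. Since $W_{k-1}$ is simply connected, the relative Hurewicz theorem shows that
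\[
\pi_{k-1}(A_k)\cong\pi_k(CA_k,A_k)\longrightarrow\pi_k(W_k,W_{k-1})
\]
is onto. Working one cell at a time, we obtain a pointed map $f_k:A_k\to A_k$ and a pointed homotopy of pairs $\Phi_s$ from $f\circ\chi_k$ to $\chi_k\circ Cf_k$. The formula
\[
(a,t)\longmapsto\begin{cases}\Phi_s\big(a,t/(1-s/2)\big),&t\le1-s/2,\\ \Phi_{2-2t}(a,1),&t\ge1-s/2\end{cases}
\]
deforms $f|_{W_k}$, relative to $W_{k-1}$, to a conical map. Extend this homotopy over $W$ one skeleton at a time, preserving the skeleta. Induction on $k$ and Proposition~\ref{conical} finish the proof.
\end{proof}

\begin{example}\label{disconnected}
Let $W$ be the disjoint union of $S^2$ and a point. A space $X$ with the same cohomology has two components, and a minimal homeomorphism must exchange them. Then $H^2(X)$ has the form $G\oplus G$, so it cannot be $\Z$. Thus Question~\ref{q1} has a negative answer for this $W$.

On the other hand, if $W$ has finitely many components and they all have the same shape, the answer is positive. Permute copies of the space from Theorem~\ref{ThmA}(1) cyclically, with return map $\varphi$.
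\end{example}

\section{$K$-theory and induced maps}\label{Sect:K}

We now build conical systems with prescribed action on cohomology and $K$-theory. For $j\ge1$, let $E^j\subseteq(S^j)^\N$ be the $j$-dimensional Hawaiian earring, consisting of the points with at most one coordinate different from the base point. It is path connected, and its reduced suspension is $E^{j+1}$. Its reduced cohomology is $M=\bigoplus_\N\Z$ in degree $j$, and its reduced $K$-theory is $M$ in degree $j$ modulo $2$. A self-map acts on both by the matrix of degrees between the spheres.

Let $E^j_m$ be the union of the spheres of index at least $m$. Call a pointed self-map of $E^j$ \emph{tame} if, for each $m$, it sends all but finitely many spheres into $E^j_m$. Compositions of tame maps are tame.

\begin{lemma}\label{earring}
Every endomorphism of $M$ is induced by a tame map of $E^j$. If $j\ge2$, then two tame maps inducing the same endomorphism are pointed homotopic.
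\end{lemma}

\begin{proof}
Suppose that the endomorphism sends the generator $e_l$ to the finite sum $\sum_kc_{kl}e_k$. In the $k$th sphere choose disjoint closed balls away from the base point, one for each $l$ with $c_{kl}\ne0$. Map each ball to the $l$th sphere with degree $c_{kl}$, sending its boundary to the base point, and send everything else to the base point. Each coordinate of this map is nonconstant on only finitely many balls. The map is therefore continuous and tame.

For $j\ge2$, Eda and Kawamura \cite{EK} proved that the degrees onto the spheres give an isomorphism $\pi_j(E^j)\cong\Z^\N$. Two tame maps send the $k$th sphere into a common $E^j_{m(k)}$, where $m(k)\to\infty$. If they induce the same endomorphism, their restrictions to this sphere are pointed homotopic within $E^j_{m(k)}\cong E^j$. These homotopies shrink to the base point, so they assemble continuously.
\end{proof}

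\begin{theorem}\label{graded}
For $3\le j\le m$, let $\tau_j$ be an automorphism of a countable abelian group $L_j$. There is a connected infinite strictly ergodic system $(X,\varphi)$ with $\dim X\le m+3$ such that $(H^j(X),\varphi^*)\cong(L_j,\tau_j)$ for $3\le j\le m$, all other reduced cohomology vanishes, and, equivariantly,
\[
K^0(X)\cong\Z\oplus\bigoplus_{j\text{ even}}L_j,\qquad K^1(X)\cong\bigoplus_{j\text{ odd}}L_j .
\]
\end{theorem}

\begin{proof}
Fix $j$ and choose an exact sequence $0\to M\xrightarrow{\,i\,}M\to L_j\to0$. Lift $\tau_j$ to an endomorphism $u_0$ of the middle term. Let $u_1$ be its restriction to the left term, so that $u_0i=iu_1$.

Take $A_1=E^{j-2}$ and a tame map $f_1$ inducing $u_1$. Then $W_1=CA_1/A_1=E^{j-1}$, and the conical map $f$ on $W_1$ is tame and induces $u_1$. Take $A_2=E^{j-1}$, a tame map $\alpha:A_2\to W_1$ inducing $i$, and a tame map $f_2:A_2\to A_2$ inducing $u_0$. By Lemma~\ref{earring}, there is a pointed homotopy from $\alpha\circ f_2$ to $f\circ\alpha$. Use it on $A_2\times[1/2,1]$ to extend $f$ to a conical map of $W=W_1\cup_\alpha CA_2$.

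We have $\dim W=j$. The exact sequence of the pair $(W,W_1)$ shows that the reduced cohomology of $W$ is $M/i(M)=L_j$, in degree $j$. The same holds in $K$-theory, modulo $2$. The map induced by $f$ on $W/W_1$ is homotopic to the suspension of $f_2$, so $f^*=\tau_j$ in both theories.

The wedge of these systems over $3\le j\le m$ is again conical. Apply Proposition~\ref{conical}, Theorem~\ref{limit} and Lemma~\ref{natext} to it.
\end{proof}

Theorem~\ref{ThmB} is the case $m=4$, with $(L_3,\tau_3)=(G_1,\sigma_1)$ and $(L_4,\tau_4)=(G_0,\sigma_0)$.

\begin{remark}
In infinite dimensions the ring structure gives an obstruction. Let $(X,\varphi)$ be minimal and let $a\in H^j(X)$ with $j>0$. Then $a$ vanishes on a closed neighbourhood of a point, and finitely many backward translates of this neighbourhood cover $X$. Hence $a\smile\varphi^*a\smile\dots\smile(\varphi^*)^Na=0$ for some $N$. The shift on the simply connected space $(S^2)^\Z$ is therefore not shape conjugate to a minimal system. So Theorem~\ref{ThmA}(2) does not extend to all simply connected compact metric spaces.
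\end{remark}

\section{First cohomology and minimal homeomorphisms of tori}\label{Sect:Tori}

\subsection{The obstruction}

The following proposition combines the semiconjugacy argument of Franks \cite{Fra} with Ma\~n\'e's theorem that a compact metric space carrying a minimal expansive homeomorphism is zero dimensional \cite{Mane}.

\begin{proposition}\label{obstruction}
Let $(X,\varphi)$ be minimal and connected, and let $q\in\Z[t]$ have no root of modulus one. Then $q(\varphi^*)$ is injective on $H^1(X)$.
\end{proposition}

\begin{proof}
Write $q=\sum_iq_it^i$, and let $u:X\to\R/\Z$ represent a class in the kernel. Then $\sum_iq_i\,u\circ\varphi^i$ lifts to a continuous function $c:X\to\R$. The Laurent coefficients of $1/q$ on the unit circle are real and summable. Hence there is $v\in C(X,\R)$ with $\sum_iq_i\,v\circ\varphi^i=c$. Replacing $u$ by $u-v$, we obtain an equivariant map $x\mapsto(u(\varphi^nx))_n$ into the compact group
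\[
\Big\{\xi\in(\R/\Z)^\Z\ \Big|\ \sum_iq_i\xi_{n+i}=0\text{ for all }n\Big\}.
\]
The shift on this group is expansive. Indeed, an element whose coordinates are all close to $0$ lifts to a bounded real solution of the recurrence, and convolution with the coefficients of $1/q$ shows that this solution is zero. The image of $X$ is thus minimal, expansive and connected. By Ma\~n\'e's theorem it is a point, so $u$ is constant.
\end{proof}

\subsection{Minimal skew products}

Let $D\in\GL(k,\Z)$ have an irreducible characteristic polynomial with a root of modulus one. Let $E\subseteq\R^k$ be the invariant subspace belonging to the roots of modulus one. Since $D$ is semisimple, we can choose a Euclidean norm for which $D|_E$ is an isometry. We give $\T^k$ the induced metric.

The closure of the image of $E$ is a nontrivial invariant subtorus, so by irreducibility it is $\T^k$. No nonzero integer functional vanishes on $E$. Avoiding countably many hyperplanes, we find a unit vector $v\in E$ generating a minimal linear flow on $\T^k$.

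\begin{lemma}\label{push}
For every nonempty open $U\subseteq\T^k$ there is $R>0$ with the following property. Let $\eta>0$, and let $C\subseteq\T^k$ be a finite union of disjoint embedded closed cubes of diameter less than $\eta$. Then there are isotopies $K_s$ and $H_s$ of $\T^k$, $0\le s\le1$, starting at the identity, such that:
\begin{enumerate}
\item $K_s$ moves each point by less than $\eta$;
\item $H_s(y)-H_{s'}(y)$ is represented by a vector in $E$ of norm at most $R|s-s'|$;
\item $H_1(K_1(C))\subseteq U$.
\end{enumerate}
\end{lemma}

It is essential that $R$ does not depend on $\eta$ or $C$.

\begin{proof}
Suppose $k\ge2$. By minimality of the linear flow, there is $R$ such that every segment $y+[0,R]v$ meets $U$. Choose an interior point $y_i$ of each cube, no two on the same orbit of the flow, and choose $r_i\in[0,R]$ with $y_i+r_iv\in U$. The segments $y_i+[0,r_i]v$ are disjoint. Choose a smooth function $\rho:\T^k\to[0,R]$ equal to $r_i$ on the $i$th segment, and let $H_s$ be the flow of $\rho v$. Then (2) holds and $H_1(y_i)\in U$. Let $K_s$, supported in slightly larger disjoint cubes, shrink the $i$th cube into the neighbourhood $H_1^{-1}(U)$ of $y_i$.

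If $k=1$, then $C$ lies in a closed arc, which some orientation preserving homeomorphism maps into $U$. Choose a lift of this homeomorphism with displacement at most twice the length of the circle. Join it linearly to the identity to obtain $H_s$, and take $K_s=\id$.
\end{proof}

\begin{theorem}\label{skew}
Let $(B,\beta)$ be an infinite minimal system, let $c:B\to\T^k$ be continuous, and let $D$ be as above. Then
\[
\psi(b,y)=(\beta(b),Dy+c(b))
\]
is a uniform limit of minimal homeomorphisms of $B\times\T^k$ covering $\beta$. In particular, it is homotopic to one.
\end{theorem}

\begin{proof}
Let $\mathcal H$ be the group of homeomorphisms of $B\times\T^k$ covering the identity of $B$. We claim that, for all nonempty open sets $V\subseteq B$ and $U\subseteq\T^k$ and all $\delta>0$, there is $G\in\mathcal H$ such that
\begin{equation}\label{claim}
d(G\psi,\psi G)\le\delta\quad\text{and every $\psi$-orbit meets }G^{-1}(V\times U).
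\end{equation}
Here $d$ is the uniform distance in the fibres.

Granting this, let $\mathcal S$ be the closure of the set of $\mathcal H$-conjugates of $\psi$ in the Polish group of homeomorphisms of $B\times\T^k$. For a nonempty open set $O$, the elements of $\mathcal S$ all of whose orbits meet $O$ form an open set. This set is dense: to approximate $G_0\psi G_0^{-1}$, apply \eqref{claim} with $V\times U\subseteq G_0^{-1}(O)$ and conjugate $\psi$ by $G_0G$. The Baire category theorem then shows that minimal homeomorphisms are dense in $\mathcal S$.

To prove the claim, take $R$ from Lemma~\ref{push}. Choose $L\in\N$ with $R/L<\delta$, and then $\eta>0$ with $\|D^i\|\eta<\delta$ for $|i|\le L+1$. Write $\psi^n(b,y)=(\beta^n(b),\psi^n_b(y))$, so that $\psi_b^n$ is affine with linear part $D^n$. Fix $b_0\in B$, and choose integers $n_0<\dots<n_k$, with gaps greater than $2L+2$, such that $\beta^{n_j}(b_0)\in V$.

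Let $\Sigma$ be a finite union of translates of coordinate subtori of codimension one, cutting $\T^k$ into cubes of diameter less than $\eta$. For almost every choice of $w_0,\dots,w_k\in\T^k$,
\[
\bigcap_{j=0}^k(\psi^{n_j}_{b_0})^{-1}(\Sigma+w_j)=\emptyset .
\]
Indeed, a point of the intersection satisfies one of finitely many systems of $k+1$ equations, each prescribing one coordinate of $\psi^{n_j}_{b_0}(y)-w_j$ for every $j$. A smooth map $\T^k\to\T^{k+1}$ has image of measure zero, so each system is insoluble for almost every $(w_j)$.

Fix such a choice. By compactness there are finite unions $C_j$ of disjoint closed cubes in the complement of $\Sigma+w_j$ such that the sets $(\psi^{n_j}_b)^{-1}(\operatorname{int}C_j)$ cover $\T^k$ for $b=b_0$. They still cover for all $b$ in an open neighbourhood $V_0$ of $b_0$. Shrink $V_0$ so that $\beta^{n_j}(V_0)\subseteq V$ for all $j$, and so that the sets $\beta^n(V_0)$, $n_0-L-1\le n\le n_k+L+1$, are disjoint. Choose a continuous $\kappa:B\to[0,1]$, compactly supported in $V_0$ and equal to $1$ near $b_0$.

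Let $K^j_s$ and $H^j_s$ be the isotopies of Lemma~\ref{push} for $C_j$. For $b\in V_0$, $0\le j\le k$ and $|i|\le L$, define $G$ on the fibre over $\beta^{n_j+i}(b)$ by
\[
G\big(\psi^i(\beta^{n_j}(b),y)\big)=\psi^i\Big(\beta^{n_j}(b),\,H^j_{\kappa(b)(1-|i|/L)}\big(K^j_{\kappa(b)}(y)\big)\Big).
\]
Let $G$ be the identity on all other fibres. It is continuous and bijective on each fibre, so $G\in\mathcal H$.

Over $\beta^{n_j+i}(V_0)$ with $-L\le i<L$, the maps $G\psi$ and $\psi G$ differ by $D^{i+1}$ applied to a vector in $E$ of norm at most $R/L$. This has norm less than $\delta$, because $D|_E$ is an isometry. For $i=L$ and $i=-L-1$, they differ by $D^{L+1}$ and $D^{-L}$, respectively, applied to a vector of norm less than $\eta$. Elsewhere they agree. Hence $d(G\psi,\psi G)\le\delta$.

Finally, every $\psi$-orbit contains a point $(b,y)$ with $\kappa(b)=1$. For some $j$ we have $\psi_b^{n_j}(y)\in C_j$, and then $G(\psi^{n_j}(b,y))\in V\times U$. This proves \eqref{claim}.
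\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
If $q$ is an irreducible factor of $\chi_A$, then $q(A^*)$ has nonzero kernel on $H^1(\T^n)$. So the condition on the factors is necessary in both parts, by Proposition~\ref{obstruction}. A minimal homeomorphism of $\T^n$ has no fixed point, so in (2) the Lefschetz number $\chi_A(1)$ must also vanish.

Conversely, suppose that the condition on the factors holds. Choose a maximal chain of $A$-invariant subspaces of $\mathbb{Q}^n$, and a basis of $\Z^n$ adapted to it. Then $A$ is block lower triangular, and its diagonal blocks $D_1,\dots,D_r$ have irreducible characteristic polynomials. Let $A_j$ be the automorphism given by the first $j$ blocks of rows and columns. It has the form
\[
A_j(x,y)=(A_{j-1}x,\,D_jy+B_jx)
\]
for an integer matrix $B_j$.

For (1), start with $\varphi_0=\zeta$. Given a minimal homeomorphism $\varphi_{j-1}$ homotopic to $\zeta\times A_{j-1}$, apply Theorem~\ref{skew} to
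\[
((z,x),y)\mapsto(\varphi_{j-1}(z,x),\,D_jy+B_jx).
\]
We obtain a minimal homeomorphism $\varphi_j$ homotopic to $\zeta\times A_j$. By Theorem~\ref{Z}, the projection is a shape conjugacy from $(Z\times\T^n,\varphi_r)$ to $(\T^n,A)$.

For (2), the equation $\chi_A(1)=0$ gives a nonzero invariant rational functional. Include its kernel in the chain, so that $D_1=(1)$. Now run the same induction without $Z$, starting from an irrational rotation $\varphi_1$ of the circle.
\end{proof}

\begin{example}
The polynomial $q=t^4-t^3-t^2-t+1$ is irreducible. It has two roots on the unit circle and a real root $\lambda\approx1.722$. By Theorem~\ref{ThmC}, there is a minimal homeomorphism of $\T^5$ whose linear part has characteristic polynomial $(t-1)q$. Thus the restriction to roots of unity proved in \cite{SU} for $n\le4$ already fails for $n=5$. By Manning's theorem \cite{Man}, every map in this homotopy class has topological entropy at least $\log\lambda$.
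\end{example}

\section{Applications to $\mathrm{C}^*$-algebras}\label{Sect:Cstar}

The systems of Theorems~\ref{ThmA} and~\ref{ThmB} are uniquely ergodic, so they have mean dimension zero \cite{LW}. Their crossed products, and the subalgebras obtained by breaking an orbit at a point, are therefore classified by the Elliott invariant and have a unique tracial state; see \cite[Section 1 and Theorem 6.1]{DPS}. Automorphisms of infinite order let us hide a great deal of topology from that invariant.

\begin{corollary}
Let $L_0$ and $L_1$ be countable abelian groups. The Jiang--Su algebra is the $\mathrm{C}^*$-algebra of a minimal orbit-breaking relation on a connected space $X$ with $\dim X\le7$ and
\[
K^0(X)\cong\Z\oplus L_0\oplus L_0,\qquad K^1(X)\cong L_1\oplus L_1 .
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{ThmB} to $G_i=L_i\oplus L_i$ and $\sigma_i(a,b)=(b,a+b)$. Both $\sigma_i$ and $\id-\sigma_i$ are invertible. By the Pimsner--Voiculescu sequence, $C(X)\rtimes_\varphi\Z$ has $K_0=\Z[1]$ and $K_1\cong\Z$. Breaking one orbit at a point leaves $K_0$ unchanged and makes $K_1$ zero, by \cite[Theorem 1.3 and Corollary 4.2]{DPS}. The resulting algebra has the Elliott invariant of the Jiang--Su algebra, so the two are isomorphic.
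\end{proof}

\end{document}
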